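\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{booktabs,microtype}
\usepackage{algorithm,algpseudocode}
\usepackage[numbers,sort&compress]{natbib}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Cx}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\fro}[1]{\lVert#1\rVert_{\mathrm F}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\tTheta}{\widetilde{\Theta}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\diag}{\operatorname{diag}}
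\newcommand{\Reg}{\mathrm{Reg}}
\newcommand{\iu}{\mathrm i}
\newcommand{\Aob}{\mathcal A_{\mathrm{ob}}}
\newcommand{\Aad}{\mathcal A_{\mathrm{ad}}}
\newcommand{\N}{\mathfrak N}

\title{Near-Optimal Complexity of Online Eigenvector Learning}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask how much computation is needed to learn an extreme eigenvector online with the regret of matrix multiplicative weights. Over $T$ rounds in dimension $n$, the best previous methods use $\tO(T^{1/4})$ matrix--vector products per round. We prove that this is optimal against adaptive adversaries: in polynomially large dimension, regret $R$ costs $\tTheta(\sqrt{T/R})$ products per round. The lower bound forces the learner to solve order $T$ copies of one hard spectral problem. Against oblivious adversaries, two products per round suffice. Oja's iteration with one random \emph{complex} step size has expected regret at most $1.6\sqrt{B\log(en)}+2\log(en)$, where $B$ bounds the loss of the best vector. It runs in $O(n^2)$ time per round, which answers an open question of Hazan, Kale, and Warmuth (2010), and it extends to subspaces of any dimension. For adaptive adversaries and explicit matrices, we attain the same order of regret in amortized time $\tO(n^2)$ per round by batching the products.
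\end{abstract}

\section{Introduction}\label{sec:intro}
In online eigenvector learning, also called online variance minimization, a learner plays a unit vector $x_t\in\R^n$ in each round $t=1,\ldots,T$ and then receives a symmetric loss matrix $0\preceq L_t\preceq I$. Its regret is
\begin{equation}\label{eq:regret}
 \Reg:=\sum_{t=1}^T x_t^\top L_tx_t-L_\star,
 \qquad L_\star:=\lambda_{\min}\Bigl(\sum_{t=1}^TL_t\Bigr).
\end{equation}
Diagonal losses give prediction with expert advice. Reading $I-L_t$ as a gain gives online principal component analysis (PCA) with one component.

Given a bound $B\ge L_\star$, the matrix multiplicative weights method, or Matrix Hedge~\cite{trw,wk06,ak}, has expected regret
\begin{equation}\label{eq:hedge}
 O\bigl(\sqrt{B\log n}+\log n\bigr).
\end{equation}
This is the optimal order already for experts, but the method computes a full matrix exponential in every round. \citet{hkw} asked whether such regret can be attained in $O(n^2)$ time per round, the time needed to read $L_t$. The closest results are due to \citet{ftcl} and \citet{cdst}. They obtain regret $\tO(\sqrt T)$ by applying a polynomial in the cumulative loss matrix to fresh random vectors. On dense inputs, a round then costs
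\begin{equation}\label{eq:previous}
 \tO\bigl(T^{1/4}\bigr)\ \text{matrix--vector products}
 \qquad\text{and}\qquad
 \tO\bigl(n^2T^{1/4}\bigr)\ \text{arithmetic operations}.
\end{equation}
To our knowledge, it has remained open whether the factor $T^{1/4}$ can be removed from either count.

We settle both questions. For matrix--vector products, the answer depends on the adversary. If the losses are fixed in advance, two products per round give \eqref{eq:hedge} (Theorem~\ref{thm:oja}). The algorithm is Oja's iteration with a step size drawn once from an arc in the complex plane. It needs $O(n^2)$ time in every round and $O(n)$ memory, so the question of \citet{hkw} has a positive answer. If the losses may depend on earlier plays, regret $R$ requires $\Omega(T^{3/2}R^{-1/2})$ products in total, even when $L_\star=0$ (Theorem~\ref{thm:lower}). The first count in \eqref{eq:previous} is then optimal up to logarithms. The second is not: our method WindowHedge attains \eqref{eq:hedge} against adaptive adversaries in total time $\tO(n^2T)$ (Theorem~\ref{thm:window}).

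Both results for adaptive adversaries have parallels in the work of \citet{zhou} on nonconvex finite sums. His lower bound replicates one hard spectrum across the components and shows that a limited budget can drive only a few copies to high Krylov degree. We let the adversary penalize every direction already played, so that the rounds are analogous to the components. Our copies do not have separate oracles, and we therefore count them by a trace inequality that does not refer to a basis. His algorithm PathVR triggers expensive refreshes by accumulated path length. WindowHedge adapts this idea and triggers them by accumulated loss.

\section{Preliminaries and Related Work}\label{sec:prelim}
For a matrix $X$, the symbols $\norm X$, $\fro X$, and $\norm X_*$ denote the spectral, Frobenius, and nuclear norms. Its conjugate transpose is $X^*$, and $\sym X=(X+X^\top)/2$. Vector norms are Euclidean, and $\log$ is the natural logarithm. A tilde in $\tO$ or $\tTheta$ suppresses factors polylogarithmic in $n$, $T$, and the inverse failure probability.

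\subsection{Adversary Classes}
All loss matrices are real and symmetric, with $0\preceq L_t\preceq I$. We consider two ways of generating them.
\begin{assumption}[Oblivious adversary]\label{ass:ob}
The matrices $L_1,\ldots,L_T$ are fixed before the game.
\end{assumption}
\begin{assumption}[Adaptive adversary]\label{ass:ad}
Each $L_t$ is a measurable function of $x_1,\ldots,x_{t-1}$.
\end{assumption}
Randomized adversaries reduce to these by conditioning on their randomness. Assumption~\ref{ass:ad} is the model of \cite{ftcl,cdst}. The adversary cannot be allowed to see $x_t$ as well, since $L_t=x_tx_t^\top$ would force linear regret. Let $\Aob(n,T,B)$ and $\Aad(n,T,B)$ be the classes of oblivious and adaptive adversaries for which $L_\star\le B$ on every sequence of plays. The choice $B=T$ imposes no restriction.

\subsection{Oracle and Algorithm Classes}
\begin{definition}\label{def:oracle}
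Before playing $x_t$, the learner may submit coefficients $a\in\R^{t-1}$ and a vector $v\in\R^n$. The matrix--vector oracle returns $\sum_{s<t}a_sL_sv$ at the cost of one query.
\end{definition}
A product with a single loss matrix and a product with the cumulative loss matrix thus have the same cost. Learners know $n$, $T$, and $B$. Their queries and plays are arbitrary measurable functions of the earlier replies and of private randomness. For a class $\mathcal A$, let $\N_R(\mathcal A)$ be the least $Q$ such that some learner makes at most $Q$ queries on every run and has $\E\,\Reg\le R$ against every adversary in $\mathcal A$.

For running times, the matrices $L_t$ are given explicitly. We count exact real operations, including elementary scalar functions and draws of scalar random variables. Table~\ref{tab:comparison} lists the bounds in both cost models.

\begin{table}[t]
\caption{Costs per round of online eigenvector learning with dense losses. Here $\omega$ is the exponent of matrix multiplication. $^\dagger$Costs are averaged over the $T$ rounds. WindowHedge attains its regret with any fixed probability below one, and its query count is shown for $B=T$. The lower bound is shown for $n\ge C_0T^{7/4}$ and $T\ge C_0\log n$, with $C_0$ a large constant.}
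\label{tab:comparison}
\centering
\footnotesize
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{lcccc}
\toprule
Method & Adversary & Regret & Queries & Time\\
\midrule
Matrix Hedge \cite{trw,wk06,ak} & adaptive & $O(\sqrt{B\log n}+\log n)$ & $n$ & $\tO(n^\omega)$\\
Compressed leader \cite{ftcl} & adaptive & $\tO(\sqrt T)$ & $\tO(T^{1/4})$ & $\tO(n^2T^{1/4})$\\
Rank-one sketch \cite{cdst} & adaptive & $O(\sqrt{T\log n})$ & $\tO(T^{1/4})$ & $\tO(n^2T^{1/4})$\\
\midrule
ComplexOja (Theorem~\ref{thm:oja}) & oblivious & $O(\sqrt{B\log n}+\log n)$ & $2$ & $O(n^2)$\\
WindowHedge (Theorem~\ref{thm:window})$^\dagger$ & adaptive & $O(\sqrt{B\log n}+\log n)$ & $\tO(T^{1/4})$ & $\tO(n^2)$\\
\midrule
Lower bound (Theorem~\ref{thm:lower})$^\dagger$ & adaptive & $O(\sqrt{T\log n})$ & $\Omega((T/\log n)^{1/4})$ & --\\
\bottomrule
\end{tabular}
\end{table}

\subsection{Related Work}\label{sec:related}
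\paragraph{Online eigenvectors and online PCA.}
Perturbed-leader methods replace the matrix exponential by an eigenvector computation, but their regret bounds grow polynomially with $n$~\cite{dttz,ghm,kw15}. \citet{ftcl} removed this growth with a sketch of rank three. \citet{cdst} reached expected regret $\sqrt{6T\log(4n)}$ with a sketch of rank one. For $k$-dimensional subspaces, \citet{wk08} and \citet{nkw} analyze capped versions of Matrix Hedge, which maintain an $n\times n$ matrix. \citet{garber} asked whether nonconvex gradient methods such as Oja's iteration~\cite{oja} can have small regret on adversarial data, and proved this in a semi-adversarial model. Theorem~\ref{thm:oja} covers every fixed sequence once the step size is allowed to be random and complex.

\paragraph{Multivariate trace inequalities.}
The analysis of Matrix Hedge rests on the Golden--Thompson inequality, whose direct extension to three matrices is false. \citet{sbt} proved a valid extension by averaging over complex exponents, and \citet{glss} gave a version on a half-disc. These inequalities are the origin of our complex step size. We apply the underlying subharmonicity argument to linear factors, with a contour chosen to give a small-loss bound.

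\paragraph{Matrix--vector lower bounds.}
\citet{ser} showed that approximating a top $k$-dimensional eigenspace takes $\Omega(k\log n/\sqrt{\mathrm{gap}})$ products. This is the closest offline result. Our reduction needs hardness of finding even a small fraction of a kernel, and we give a short direct proof. It uses the fact, exploited by \citet{bhsw}, that the unexplored part of a Wishart matrix is again Wishart. \citet{wufang} recently used related conditioning for matrix games. For the experts problem, \citet{pengzhang} separate oblivious from adaptive adversaries in terms of memory. We are not aware of an earlier matrix--vector lower bound for \eqref{eq:regret} that is superlinear in $T$.

\section{Upper Bounds}\label{sec:upper}
Section~\ref{sec:oja} treats oblivious adversaries and Section~\ref{sec:window} treats adaptive ones.

\subsection{Oja's Iteration with a Complex Step Size}\label{sec:oja}
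We state the algorithm for a more general game. The learner plays a real orthogonal projector $X_t$ of rank $k\le n$, and the outcome of round $t$ is $\tr(L_tX_t)$. A sign $\sigma$ specifies whether outcomes are losses ($\sigma=1$) or gains ($\sigma=-1$). Accordingly, $L_\star$ is the sum of the $k$ smallest or the $k$ largest eigenvalues of $\sum_tL_t$, and $\Reg=\sigma(\sum_t\tr(L_tX_t)-L_\star)$. Problem \eqref{eq:regret} is the case $k=\sigma=1$.

\begin{algorithm}[t]
\caption{ComplexOja}\label{alg:oja}
\begin{algorithmic}[1]
\Statex \textbf{Input:} rank $k$, sign $\sigma\in\{1,-1\}$, radius $0<r<1$.
\State Draw $\theta$ with density $\frac2\pi\cos^2\theta$ on $(-\frac\pi2,\frac\pi2)$; set $w\gets re^{\iu\theta}$ and $z\gets2\sigma w/(1+\sigma w)$.
\State $V_1\gets$ an orthonormal basis of the range of a standard complex Gaussian $n\times k$ matrix.
\For{$t=1,\ldots,T$}
 \State Play a random real projector $X_t$ of rank $k$ with conditional mean $\re(V_tV_t^*)$.
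 \State $V_{t+1}\gets$ an orthonormal basis of the range of $V_t-zL_tV_t$.
\EndFor
\end{algorithmic}
\end{algorithm}

In Algorithm~\ref{alg:oja}, the real part is taken entrywise. For $k=1$, write $V_t=a+\iu b$ with $a,b\in\R^n$. The learner plays $a/\norm a$ with probability $\norm a^2$, and $b/\norm b$ otherwise. Appendix~\ref{app:oja} describes the rounding for larger $k$.

To see the role of the complex step size, take $k=\sigma=1$ and put $P(z)=(I-zL_T)\cdots(I-zL_1)$. The unnormalized iterate shrinks whenever the learner incurs loss, so a lower bound on $\norm{P(z)}$ gives an upper bound on the total loss. Since the factors do not commute, $L_\star$ does not directly control this norm at a given $z$. It does control a derivative: if $u$ is the best vector, then $u^\top P(z)u=1-zL_\star+O(z^2)$. The next lemma, a weak form of Carleman's formula, turns this derivative into a lower bound on an average over an arc.

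\begin{lemma}\label{lem:halfdisc}
Let $g$ be holomorphic near $\{w:\abs w\le r,\ \re w\ge0\}$. If $g(0)=1$ and $\abs{g(\iu y)}\le1$ for $-r\le y\le r$, then
\[
 \re g'(0)\le\frac2{\pi r}\int_{-\pi/2}^{\pi/2}\log\abs{g(re^{\iu\theta})}\cos\theta\,d\theta .
\]
\end{lemma}
The map $w\mapsto z$ in Algorithm~\ref{alg:oja} sends the imaginary axis into the circle $\abs{1-z}=1$. There every factor $I-zL_t$ is a contraction, which verifies the hypothesis of the lemma.

\begin{theorem}\label{thm:oja}
Let $H=\log\bigl(ek\binom nk\bigr)$. Under Assumption~\ref{ass:ob}, Algorithm~\ref{alg:oja} satisfies
\begin{equation}\label{eq:ojabound}
 \sigma\,\E\sum_{t=1}^T\tr(L_tX_t)\le(1+\sigma r)^2\Bigl(\sigma L_\star+\frac H{\pi r}\Bigr).
\end{equation}
If $L_\star\le B$ and $r=\sqrt{H/(2\pi(B+H))}$, then $\E\,\Reg\le1.6\sqrt{BH}+2H$. Each round uses $2k$ real products with $L_t$, another $O(nk^2)$ operations, and, for $k>1$, one symmetric eigendecomposition of order $2k$. The working memory is $O(nk)$.
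\end{theorem}
\begin{corollary}\label{cor:hkw}
For every loss sequence with $L_\star\le B$, problem \eqref{eq:regret} can be solved with expected regret at most $1.6\sqrt{B\log(en)}+2\log(en)$ using $O(n^2)$ operations in every round.
\end{corollary}
The corollary is the case $k=\sigma=1$. Since $H\le2k\log(en/k)$, the choice $B=kT$ gives regret $O(k\sqrt{T\log(en/k)})$ for rank $k$, which is the minimax order for dense matrices and $k\le n/2$~\cite{nkw}. For PCA with one component and gains $L_t=y_ty_t^\top$, a round takes only $O(n)$ operations. Lemma~\ref{lem:halfdisc} and Theorem~\ref{thm:oja} are proved in Appendix~\ref{app:oja}.

\subsection{Loss-Based Windows}\label{sec:window}
An adaptive adversary can learn the random choices of Algorithm~\ref{alg:oja} from its plays. We therefore give every round its own Gaussian seed. To process many seeds together, we need a strategy whose expensive factors are known well before they are used.

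Write $\ell_t=x_t^\top L_tx_t$ and $G_t=\beta\ell_tI-\eta L_t$, with $\beta$ slightly smaller than the learning rate $\eta$. WindowHedge (Algorithm~\ref{alg:window}) divides the rounds into windows. Consider a window that starts after round $s$, and let $p\ge0$ count its completed rounds. For $p\ge1$, let $b(p)$ be the largest power of two dividing $p$, and put $p^-=p-b(p)$. We define
\begin{equation}\label{eq:factors}
 \begin{gathered}
 Y=\sum_{j=1}^sG_j,\qquad
 c_p=1-\beta\sum_{j=1}^p\ell_{s+j},\qquad
 K_p=c_{p^-}\Bigl(c_pI+\eta\sum_{j=p^-+1}^{p}L_{s+j}\Bigr)^{-1},\\
 M_0=e^{Y/2},\qquad M_p=K_pM_{p^-}.
 \end{gathered}
\end{equation}
In round $s+p+1$, the learner plays a random unit vector whose second moment is approximately $M_pM_p^\top/\fro{M_p}^2$. For $p=0$, this is the density matrix of Matrix Hedge. For larger $p$, it is corrected by one resolvent for each nonzero binary digit of $p$, as in the logarithmic method of \citet{bs}. The window closes once $c_p<3/4$, that is, after the learner has lost about $1/(4\eta)$.

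The play is obtained by rejection sampling. Given columns $y_1,\ldots,y_{m+m^2}$, the routine $\mathrm{Select}$ computes $S=\sum_{i\le m}\norm{y_i}^2$ and accepts each $y_i$ with $i>m$ independently with probability $\min\{1,\norm{y_i}^2/S\}$. It returns the first accepted column, normalized. If $S=0$ or no column is accepted, it returns the first standard basis vector $e_1$.

For a target regret $R$ and a failure probability $\delta$, the parameters are
\begin{equation}\label{eq:params}
 \Lambda=\log\frac{12n}\delta,\qquad
 \eta=\frac{4\Lambda}R,\qquad
 \beta=\eta(1-4\eta),\qquad
 m=\Bigl\lceil24\log\frac{18T}\delta\Bigr\rceil .
\end{equation}

\begin{algorithm}[t]
\caption{WindowHedge}\label{alg:window}
\begin{algorithmic}[1]
\Statex \textbf{Input:} parameters \eqref{eq:params}; matrix functions are approximated as in Lemma~\ref{lem:implement}.
\State $s\gets0$, $Y\gets0$, $c_0\gets1$.
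\For{$t=1,\ldots,T$}
 \State $p\gets t-1-s$.
 \If{$p=0$ or $p\in\{1,2,4,8,\ldots\}$}
  \State Draw standard Gaussian seeds $\Omega_j\in\R^{n\times(m+m^2)}$ for $p\le j<\max\{2p,1\}$.
  \State Replace each of these $\Omega_j$ by $e^{Y/2}\Omega_j$, in one batch.
 \EndIf
 \State \textbf{if} $p\ge1$ \textbf{then} replace $\Omega_j$ by $K_p\Omega_j$ for $p\le j<p+b(p)$, in one batch.
 \State Play $x_t\gets\mathrm{Select}(\Omega_p)$; set $\ell_t\gets x_t^\top L_tx_t$ and $c_{p+1}\gets c_p-\beta\ell_t$.
 \State \textbf{if} $c_{p+1}<3/4$ \textbf{then} set $s\gets t$ and $Y\gets\sum_{j\le t}G_j$, and discard all seeds.
\EndFor
\end{algorithmic}
\end{algorithm}

Each resolvent in \eqref{eq:factors} solves a proximal maximization problem. Merging two consecutive problems can only lower their total value, and by the Golden--Thompson inequality the same holds for a refresh. This yields a potential that behaves like the one for Matrix Hedge.
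\begin{lemma}\label{lem:potential}
Let $\eta\le1/8$, and write $M^{(t)}$ for the matrix $M_p$ of round $t$. For all plays and losses, there are numbers $\Psi_0=n,\Psi_1,\ldots,\Psi_T$, with $\Psi_t$ determined by the first $t$ rounds, such that
\begin{enumerate}
\item[(a)] $\tr\exp(\sum_{j\le t}G_j)\le\Psi_t$;
\item[(b)] $\fro{M^{(t)}}^2\le2\Psi_{t-1}$;
\item[(c)] $\Psi_t\le\Psi_{t-1}+\eta(1-2\eta)\tr\bigl((M^{(t)})^\top(\ell_tI-L_t)M^{(t)}\bigr)$.
\end{enumerate}
\end{lemma}
Under exact sampling, the last term in (c) has conditional mean zero, so $\Psi_t$ is a supermartingale. Part~(a) then bounds the regret.
\begin{theorem}\label{thm:window}
Let $0<\delta<1$ and $R\ge\max\{8\sqrt{B\Lambda},32\Lambda\}$. Against every adversary in $\Aad(n,T,B)$, Algorithm~\ref{alg:window} has $\Reg\le R$ with probability at least $1-\delta$. It can be implemented with
\[
 \tO\bigl(T+T^{3/2}R^{-1/2}\bigr)
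\]
queries. If the loss matrices are given explicitly, it can be implemented with $\tO(n^2T)$ operations.
\end{theorem}
The running time comes from two balances. First, the exponent of matrix multiplication is below $5/2$~\cite{cw}, so an $n\times n$ matrix can be applied to $q\le n$ vectors in time $O(n^2\sqrt q)$. A resolvent that covers $q$ rounds has polynomial degree $\tO(\sqrt q)$ and is applied to $\tO(q)$ vectors. It thus costs $\tO(n^2)$ per covered round. Second, the exponential has degree $\tO(\sqrt{1+\eta T})$, but the loss-based rule opens only $O(\eta B+\Lambda)$ windows, however large $T$ is. Since $\eta^2B\le\Lambda$, all refreshes together cost $\tO(n^2T)$. Appendix~\ref{app:window} contains the proofs.

\section{Lower Bound for Adaptive Adversaries}\label{sec:lower}
Section~\ref{sec:instance} defines an adversary that forces the learner to find order $T$ independent directions of small Rayleigh quotient. Section~\ref{sec:counting} shows that the costs of these directions add up.

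\subsection{A Wishart Instance with Penalized Plays}\label{sec:instance}
Let $Z\in\R^{n\times(n-T)}$ have independent standard Gaussian entries, and let $\Pi_t$ be the orthogonal projector onto the span of $x_1,\ldots,x_{t-1}$. The adversary uses
\begin{equation}\label{eq:instance}
 W=\frac{ZZ^\top}{9n},\qquad L_t=\frac{W+\Pi_t}2 .
\end{equation}
The kernel of $W$ has dimension at least $T$, so it contains a unit vector orthogonal to $x_1,\ldots,x_{T-1}$. Hence $L_\star=0$ for all plays. Whenever $\norm W\le1$, the adversary belongs to $\Aad(n,T,0)$, and
\begin{equation}\label{eq:regsplit}
 2\,\Reg=\sum_{t=1}^Tx_t^\top Wx_t+\sum_{t=1}^T\norm{\Pi_tx_t}^2 .
\end{equation}
Put $\gamma=\sqrt{R/T}$. For regret $O(R)$, a typical play must have Rayleigh quotient $O(\gamma^2)$ and must be nearly orthogonal to the earlier plays.

The following picture motivates the proof. In high dimension, the Lanczos process on $W$ sees an almost constant tridiagonal chain, and each new starting vector begins another copy of it. One copy yields Rayleigh quotient $\gamma^2$ after about $1/\gamma$ steps. Thus $N$ queries should complete only $O(\gamma N)$ copies. \citet{zhou} makes such a count by assigning each copy to its own component oracle. Here a single query may mix all copies, so there is no counter for an individual copy.

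\subsection{Counting Copies without Owners}\label{sec:counting}
We replace the counters by two properties that survive arbitrary mixing. The explored part of $W$ has a triangular factor with diagonal close to one, and the symmetric part of this factor is nearly positive semidefinite.
\begin{lemma}\label{lem:triangular}
Let $T\le N\le n/2$. Let $V=[v_1,\ldots,v_N]$ have orthonormal columns, where each $v_j$ is a measurable function of $Wv_1,\ldots,Wv_{j-1}$. Then, almost surely, $9V^\top WV=FF^\top$ for a lower triangular matrix $F$. For a universal constant $C_1$, with probability at least $9/10$,
\[
 \min_jF_{jj}\ge1-C_1\sqrt{N/n}
 \qquad\text{and}\qquad
 \sym F\succeq-C_1\sqrt{N/n}\,I .
\]
\end{lemma}
\begin{lemma}\label{lem:count}
Let $\gamma>0$, and let $F\in\R^{N\times N}$ be triangular with $\min_jF_{jj}\ge1/2$ and $\sym F\succeq-\gamma I$. Every real matrix $X$ with $N$ rows satisfies
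\[
 \norm X_*^2\le\frac{2N}\gamma\bigl(\fro{F^\top X}+2\gamma\fro X\bigr)^2 .
\]
\end{lemma}
Taking $X$ with orthonormal columns shows that $F$ has at most $18\gamma N$ singular values below $\gamma$, which is the desired count. Lemma~\ref{lem:count} is a finite-dimensional relative of classical weak-type estimates for Volterra operators~\cite{gk}.

We apply the lemma to the matrix of plays. By \eqref{eq:regsplit}, its nuclear norm is of order $T$, while the expression in parentheses is $O(\sqrt R)$. This gives $N=\Omega(T/\gamma)$. The two lemmas and the resulting theorem are proved in Appendix~\ref{app:lower}.
\begin{theorem}\label{thm:lower}
There are universal constants $c,C>0$ such that, for $B\ge0$, $0<R\le c^2T$, and $n\ge CT^{5/2}R^{-3/2}$,
\[
 \N_R\bigl(\Aad(n,T,B)\bigr)\ge c\,T^{3/2}R^{-1/2}.
\]
The bound remains valid if a query $v$ in round $t$ returns all of $L_1v,\ldots,L_{t-1}v$.
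\end{theorem}

\section{Near-Optimal Complexity}\label{sec:results}
Together, the three theorems determine the query complexity against adaptive adversaries and separate it from the oblivious case. Appendix~\ref{app:results} checks the parameter ranges.
\begin{theorem}\label{thm:matching}
There are universal constants $c,C>0$ such that the following holds. If $n\ge CT^{5/2}R^{-3/2}$ and $C(\sqrt{B\log n}+\log n)\le R\le c^2T$, then
\[
 \N_R\bigl(\Aad(n,T,B)\bigr)=\tTheta\bigl(T^{3/2}R^{-1/2}\bigr),
 \qquad
 \N_R\bigl(\Aob(n,T,B)\bigr)\le2T .
\]
\end{theorem}
For $B=T$ and $R\asymp\sqrt{T\log n}$, the adaptive complexity is $\tTheta(T^{5/4})$. In terms of the average regret $\varepsilon=R/T$, this is $\tTheta(\varepsilon^{-5/2})$, so the methods of \citet{ftcl} and \citet{cdst} are query-optimal up to logarithms. For $B=0$ and $R\asymp\log n$, the separation is larger: adaptive adversaries require $\tTheta(\sqrt T)$ queries per round, while two suffice for oblivious ones. Theorem~\ref{thm:lower} also explains the batching in WindowHedge. A learner that accesses dense losses only through separate products, each costing $n^2$ operations, cannot match the running time in Theorem~\ref{thm:window}.

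\section{Conclusion}\label{sec:conclusion}
The regret of Matrix Hedge can be attained in $O(n^2)$ time per round on every fixed loss sequence. Against adaptive adversaries, a Wishart instance makes $\tTheta(\sqrt{T/R})$ products per round necessary, and batching keeps the amortized time at $\tO(n^2)$. Some limitations remain. The guarantee for ComplexOja holds in expectation. The time bound for WindowHedge is amortized, has logarithmic factors, and relies on fast matrix multiplication. The lower bound needs a dimension larger than the horizon. It would be interesting to remove these restrictions, and to decide whether $o(1)$ queries per round can give optimal regret against oblivious adversaries.

\begingroup
\small
\begin{thebibliography}{99}

\bibitem[Allen-Zhu and Li(2017)]{ftcl}
Z.~Allen-Zhu and Y.~Li.
Follow the compressed leader: Faster online learning of eigenvectors and faster MMWU.
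In \emph{ICML}, 2017.

\bibitem[Arora and Kale(2007)]{ak}
S.~Arora and S.~Kale.
A combinatorial, primal-dual approach to semidefinite programs.
In \emph{STOC}, 2007.

\bibitem[Bentley and Saxe(1980)]{bs}
J.~L. Bentley and J.~B. Saxe.
Decomposable searching problems I: Static-to-dynamic transformation.
\emph{Journal of Algorithms}, 1(4), 1980.

\bibitem[Bhatia(1997)]{bhatia}
R.~Bhatia.
\emph{Matrix Analysis}.
Springer, 1997.

\bibitem[Braverman et~al.(2020)]{bhsw}
M.~Braverman, E.~Hazan, M.~Simchowitz, and B.~Woodworth.
The gradient complexity of linear regression.
In \emph{COLT}, 2020. arXiv:1911.02212.

\bibitem[Carmon et~al.(2019)]{cdst}
Y.~Carmon, J.~C. Duchi, A.~Sidford, and K.~Tian.
A rank-1 sketch for matrix multiplicative weights.
In \emph{COLT}, 2019. arXiv:1903.02675.

\bibitem[Coppersmith and Winograd(1990)]{cw}
D.~Coppersmith and S.~Winograd.
Matrix multiplication via arithmetic progressions.
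\emph{Journal of Symbolic Computation}, 9(3), 1990.

\bibitem[Davidson and Szarek(2001)]{ds}
K.~R. Davidson and S.~J. Szarek.
Local operator theory, random matrices and Banach spaces.
In \emph{Handbook of the Geometry of Banach Spaces}, volume~1. Elsevier, 2001.

\bibitem[Dwork et~al.(2014)]{dttz}
C.~Dwork, K.~Talwar, A.~Thakurta, and L.~Zhang.
Analyze Gauss: Optimal bounds for privacy-preserving principal component analysis.
In \emph{STOC}, 2014.

\bibitem[Garber(2019)]{garber}
D.~Garber.
On the regret minimization of nonconvex online gradient ascent for online PCA.
In \emph{COLT}, 2019.

\bibitem[Garber et~al.(2015)]{ghm}
D.~Garber, E.~Hazan, and T.~Ma.
Online learning of eigenvectors.
In \emph{ICML}, 2015.

\bibitem[Garg et~al.(2018)]{glss}
A.~Garg, Y.~T. Lee, Z.~Song, and N.~Srivastava.
A matrix expander Chernoff bound.
In \emph{STOC}, 2018.

\bibitem[Gohberg and Krein(1970)]{gk}
I.~C. Gohberg and M.~G. Krein.
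\emph{Theory and Applications of Volterra Operators in Hilbert Space}.
American Mathematical Society, 1970.

\bibitem[Hazan et~al.(2010)]{hkw}
E.~Hazan, S.~Kale, and M.~K. Warmuth.
On-line variance minimization in $O(n^2)$ per trial?
Open problem, \emph{COLT}, 2010.

\bibitem[Kot{\l}owski and Warmuth(2015)]{kw15}
W.~Kot{\l}owski and M.~K. Warmuth.
PCA with Gaussian perturbations.
arXiv preprint, 2015.

\bibitem[Nie et~al.(2016)]{nkw}
J.~Nie, W.~Kot{\l}owski, and M.~K. Warmuth.
Online PCA with optimal regret.
\emph{Journal of Machine Learning Research}, 17, 2016.

\bibitem[Oja(1982)]{oja}
E.~Oja.
Simplified neuron model as a principal component analyzer.
\emph{Journal of Mathematical Biology}, 15, 1982.

\bibitem[Peng and Zhang(2023)]{pengzhang}
B.~Peng and F.~Zhang.
Online prediction in sub-linear space.
In \emph{SODA}, 2023.

\bibitem[Ransford(1995)]{ransford}
T.~Ransford.
\emph{Potential Theory in the Complex Plane}.
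Cambridge University Press, 1995.

\bibitem[Sachdeva and Vishnoi(2014)]{sv}
S.~Sachdeva and N.~K. Vishnoi.
Faster algorithms via approximation theory.
\emph{Foundations and Trends in Theoretical Computer Science}, 9(2), 2014.

\bibitem[Simchowitz et~al.(2018)]{ser}
M.~Simchowitz, A.~El~Alaoui, and B.~Recht.
Tight query complexity lower bounds for PCA via finite sample deformed Wigner law.
In \emph{STOC}, 2018. arXiv:1804.01221.

\bibitem[Sutter et~al.(2017)]{sbt}
D.~Sutter, M.~Berta, and M.~Tomamichel.
Multivariate trace inequalities.
\emph{Communications in Mathematical Physics}, 352, 2017.

\bibitem[Tsuda et~al.(2005)]{trw}
K.~Tsuda, G.~R\"atsch, and M.~K. Warmuth.
Matrix exponentiated gradient updates for on-line learning and Bregman projection.
\emph{Journal of Machine Learning Research}, 6, 2005.

\bibitem[Vershynin(2018)]{vershynin}
R.~Vershynin.
\emph{High-Dimensional Probability}.
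Cambridge University Press, 2018.

\bibitem[Warmuth and Kuzmin(2006)]{wk06}
M.~K. Warmuth and D.~Kuzmin.
Online variance minimization.
In \emph{COLT}, 2006.

\bibitem[Warmuth and Kuzmin(2008)]{wk08}
M.~K. Warmuth and D.~Kuzmin.
Randomized online PCA algorithms with regret bounds that are logarithmic in the dimension.
\emph{Journal of Machine Learning Research}, 9, 2008.

\bibitem[Wu and Fang(2026)]{wufang}
W.~Wu and C.~Fang.
Randomized matvec lower bounds for simplex-based matrix games.
arXiv:2610.02095, 2026.

\bibitem[Zhou(2026)]{zhou}
Q.~Zhou.
Near-optimal complexity of finding approximate local minima of nonconvex finite sums.
arXiv:2611.05807, 2026.

\end{thebibliography}
\endgroup

\clearpage
\appendix
\section{Proofs for Section~\ref{sec:upper}}
\subsection{Proofs of Lemma~\ref{lem:halfdisc} and Theorem~\ref{thm:oja}}\label{app:oja}
\begin{proof}[Proof of Lemma~\ref{lem:halfdisc}]
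By rescaling, assume $r=1$. Fix $a>0$ and put $\phi(\theta)=\max\{\log\abs{g(e^{\iu\theta})},-a\}$ for $\abs\theta<\pi/2$. Extend $\phi$ to the circle by $\phi(\pi-\theta)=-\phi(\theta)$, and let $h$ be its Poisson integral. Then $h$ is bounded and harmonic in the unit disc. It vanishes on the imaginary diameter and has continuous boundary values $\phi$ on the open right semicircle.

On the open half-disc, $\log\abs g-h$ is subharmonic and bounded above. Its upper limit is at most zero at every boundary point other than $\pm\iu$. The extended maximum principle allows finitely many exceptional boundary points~\cite[Theorem~3.6.9]{ransford}, so $\log\abs g\le h$ on the half-disc.

Both functions vanish at the origin and are smooth near it. We may therefore compare their derivatives along the positive real axis. The Poisson kernel $(1-x^2)/(1-2x\cos\theta+x^2)$ has derivative $2\cos\theta$ at $x=0$, which gives
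\[
 \re g'(0)\le\frac1\pi\int_{-\pi}^{\pi}\phi(\theta)\cos\theta\,d\theta
 =\frac2\pi\int_{-\pi/2}^{\pi/2}\phi(\theta)\cos\theta\,d\theta .
\]
Let $a\to\infty$ and apply monotone convergence.
\end{proof}

\begin{lemma}\label{lem:overlap}
For every fixed $A\in\Cx^{n\times k}$ with $A^*A=I$, the initial frame of Algorithm~\ref{alg:oja} satisfies $\E[-\log\abs{\det(A^*V_1)}^2]\le H$.
\end{lemma}
\begin{proof}
Let $\Omega$ be the Gaussian matrix that defines $V_1$. Then $\abs{\det(A^*V_1)}^2=\abs{\det(A^*\Omega)}^2/\det(\Omega^*\Omega)$, and $A^*\Omega$ is a standard complex Gaussian $k\times k$ matrix. By Gram--Schmidt, the numerator is a product of gamma variables with shapes $1,\ldots,k$. The denominator is a product of gamma variables with shapes $n-k+1,\ldots,n$. The expected logarithm of a gamma variable with shape $j$ and unit scale is the digamma value $\psi(j)\in[\log j-1/j,\log j]$. The expectation in the lemma therefore equals
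\[
 \sum_{j=1}^k\bigl(\psi(n-k+j)-\psi(j)\bigr)\le\log\binom nk+\sum_{j=1}^k\frac1j\le H.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:oja}]
For $\abs w<1$, put
\[
 z(w)=\frac{2\sigma w}{1+\sigma w},\qquad
 \kappa(w)=1-\abs{1-z(w)}^2=\frac{4\sigma\re w}{\abs{1+\sigma w}^2}.
\]
Since $L_t^2\preceq L_t$, we have
\begin{equation}\label{eq:contraction}
 (I-zL_t)^*(I-zL_t)=I-2(\re z)L_t+\abs z^2L_t^2\preceq I-\kappa L_t .
\end{equation}
Also $\re(1-z)=(1-\abs w^2)/\abs{1+\sigma w}^2>0$. The eigenvalues of $I-zL_t$ lie on the segment between $1$ and $1-z$, so this matrix is invertible and the iteration is well defined.

\emph{The comparator.}
Let $U\in\R^{n\times k}$ have orthonormal columns with $\sum_t\tr(U^\top L_tU)=L_\star$. Define
\[
 P=(I-z(w)L_T)\cdots(I-z(w)L_1),\qquad g(w)=\det(U^\top PU).
\]
The function $g$ is holomorphic for $\abs w<1$, with $g(0)=1$ and $g'(0)=-2\sigma L_\star$. On the imaginary axis, $\kappa=0$, so \eqref{eq:contraction} gives $\norm P\le1$ and $\abs g\le1$. By Lemma~\ref{lem:halfdisc},
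\begin{equation}\label{eq:comparator}
 -\frac1{\pi r}\int_{-\pi/2}^{\pi/2}\log\abs{g(re^{\iu\theta})}\cos\theta\,d\theta\le\sigma L_\star .
\end{equation}

\emph{The learner.}
Fix $\theta$ and $w=re^{\iu\theta}$. Write $(I-zL_t)V_t=V_{t+1}D_t$ with $D_t\in\Cx^{k\times k}$, so that $PV_1=V_{T+1}D_T\cdots D_1$. For positive definite $S$, we have $\log\det S\le\tr(S-I)$. Together with \eqref{eq:contraction}, this gives
\begin{equation}\label{eq:volumeupper}
 \log\det(V_1^*P^*PV_1)=\sum_t\log\det(D_t^*D_t)\le-\kappa\sum_t\tr(V_t^*L_tV_t).
\end{equation}
For a lower bound, factor $P^*U=AD$ with $A^*A=I$ and $D\in\Cx^{k\times k}$. Then $\abs{g(w)}=\abs{\det D}\,\abs{\det(A^*U)}\le\abs{\det D}$. Since $UU^\top\preceq I$,
\begin{equation}\label{eq:volumelower}
 \det(V_1^*P^*PV_1)\ge\abs{\det(U^\top PV_1)}^2\ge\abs{g(w)}^2\abs{\det(A^*V_1)}^2 .
\end{equation}
By Assumption~\ref{ass:ob}, $A$ does not depend on $V_1$. Since $L_t$ is real and symmetric, $\tr(V_t^*L_tV_t)=\tr(L_t\re(V_tV_t^*))$. Put $f(\theta)=\E[\sum_t\tr(L_tX_t)\mid\theta]\ge0$. Then \eqref{eq:volumeupper}, \eqref{eq:volumelower}, and Lemma~\ref{lem:overlap} imply
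\[
 \frac{4\sigma r\cos\theta}{(1+\sigma r)^2}f(\theta)\le\kappa(w)f(\theta)\le-2\log\abs{g(w)}+H .
\]
The first inequality uses $\abs{1+w}\le1+r$ for $\sigma=1$ and $\abs{1-w}\ge1-r$ for $\sigma=-1$. Multiply by $\cos\theta/(2\pi r)$, integrate, and apply \eqref{eq:comparator}:
\[
 \frac\sigma{(1+\sigma r)^2}\int_{-\pi/2}^{\pi/2}f(\theta)\,\frac2\pi\cos^2\theta\,d\theta
 \le\sigma L_\star+\frac H{\pi r}.
\]
This is \eqref{eq:ojabound}.

\emph{Tuning.}
For either sign, \eqref{eq:ojabound} and $0\le L_\star\le B$ give
\[
 \E\,\Reg\le2rB+\frac H{\pi r}+r^2B+\frac{(2+r)H}\pi .
\]
For the stated radius, $r<0.4$. The four terms are at most $\sqrt{2BH/\pi}$, $\sqrt{2BH/\pi}+0.8H$, $0.16H$, and $0.77H$, respectively. Their sum is at most $1.6\sqrt{BH}+2H$.

\emph{Rounding and cost.}
The matrix $\re(V_tV_t^*)$ is the average of a projector and its complex conjugate. Its eigenvalues therefore lie in $[0,1]$ and sum to $k$. It equals $EE^\top$ for $E=[\re V_t,\operatorname{Im}V_t]\in\R^{n\times2k}$, so its nonzero eigenpairs can be obtained from $E^\top E$. Arrange the nonzero eigenvalues as the lengths of consecutive half-open intervals covering $[0,k)$, and draw $u$ uniformly from $[0,1)$. Select the eigenvectors whose intervals contain one of $u,u+1,\ldots,u+k-1$. Exactly $k$ are selected, each with probability equal to its eigenvalue. They form an orthonormal basis of a projector with the required mean. Finally, $L_tV_t$ takes $2k$ real products, and orthonormalization takes $O(nk^2)$ operations.
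\end{proof}

\subsection{Loss-Based Windows}\label{app:window}
Throughout, $\eta\le1/8$, so $0<\beta\le\eta$. A round lowers $c_p$ by at most $1/8$. Hence $1/2\le c_p\le1$ up to and including the index at which a window closes.

\subsubsection{Basic Lemmas}
For $c>0$, a symmetric matrix $S\prec cI$, and $M\in\R^{n\times n}$, define
\[
 \Gamma(S,c,M)=\max_{X\in\R^{n\times n}}\bigl\{\tr(X^\top SX)-c\fro{X-M}^2\bigr\}.
\]
The maximizer is $c(cI-S)^{-1}M$, and
\begin{equation}\label{eq:gamma}
 \Gamma(S,c,M)=\tr\bigl(M^\top[c^2(cI-S)^{-1}-cI]M\bigr)
 =\tr\bigl(M^\top[S+S^2(cI-S)^{-1}]M\bigr).
\end{equation}

\begin{lemma}[Merging]\label{lem:merge}
Let $c,c'>0$, $S\preceq(c-c')I$, $S'\prec c'I$, and $M'=c(cI-S)^{-1}M$. Then
\[
 \Gamma(S+S',c,M)\le\Gamma(S,c,M)+\Gamma(S',c',M').
\]
\end{lemma}
\begin{proof}
Expanding the quadratic around its maximizer $M'$ gives, for every $X$,
\[
 \begin{aligned}
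 \tr(X^\top SX)-c\fro{X-M}^2
 &=\Gamma(S,c,M)-\tr\bigl((X-M')^\top(cI-S)(X-M')\bigr)\\
 &\le\Gamma(S,c,M)-c'\fro{X-M'}^2 .
 \end{aligned}
\]
Add $\tr(X^\top S'X)$ and maximize over $X$.
\end{proof}

\begin{lemma}[Sampling]\label{lem:select}
For every $M\ne0$, there is a law $\mu_M$ on unit vectors with second moment $MM^\top/\fro M^2$ and the following property. If $m\ge24$ and $\Omega$ is a standard Gaussian $n\times(m+m^2)$ matrix, then the law of $\mathrm{Select}(M\Omega)$ is within total variation distance $9e^{-m/24}$ of $\mu_M$.
\end{lemma}
\begin{proof}
Normalize $\fro M=1$, and put $\zeta=\norm{Mg}^2$ for a standard Gaussian vector $g$. Let $\mu_M$ be the law of $Mg/\norm{Mg}$ when the Gaussian measure is reweighted by the density $\zeta$. Its second moment is $\E[Mgg^\top M^\top]=MM^\top$.

The variable $\zeta$ is a convex combination of $\chi_1^2$ variables. Thus $\E\zeta=1$, $\E\zeta^2\le3$, and $\E e^{\zeta/4}\le\sqrt2$. Moreover, $\E e^{-\zeta/6}\le1-\frac16+\frac3{72}\le e^{-1/8}$. By Chernoff's bound, the normalizer $S$ in $\mathrm{Select}$ lies in $[m/2,2m]$ except with probability $2e^{-m/24}$. Condition on such a value. Then
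\[
 \rho:=\E\max\{\zeta-S,0\}\le\int_{m/2}^\infty\sqrt2\,e^{-x/4}\,dx=4\sqrt2\,e^{-m/8}\le\frac12 .
\]
An accepted seed has density $\min\{\zeta,S\}/(1-\rho)$ relative to the Gaussian measure. This density and $\zeta$ both dominate $\min\{\zeta,S\}$, which has mass $1-\rho$. The two laws are therefore within distance $\rho$. Each trial is accepted with probability $(1-\rho)/S\ge1/(4m)$, so all $m^2$ trials fail with probability at most $e^{-m/4}$. The three errors sum to at most $9e^{-m/24}$.
\end{proof}

\begin{lemma}[Implementation]\label{lem:implement}
Algorithm~\ref{alg:window} can be implemented so that, in round $t$, the input of $\mathrm{Select}$ is $\widetilde M^{(t)}$ times the seed of that round. Here $\widetilde M^{(t)}$ is determined by the earlier plays and losses, and
\[
 \fro{\widetilde M^{(t)}-M^{(t)}}\le1/T\qquad\text{whenever }Y\preceq\Lambda I .
\]
A window of $\tau$ rounds can be run with $\tO(\tau\sqrt{1+\eta T})$ queries. With explicit matrices, it can be run with $\tO(n^2\tau+n^2\sqrt{(1+\eta T)\tau})$ operations, after a single precomputation of cost $\tO(T)$.
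\end{lemma}
\begin{proof}
The factor $K_p$ occurs in $M_j$ exactly when $p\le j<p+b(p)$. The algorithm applies $M_0$ and then these factors, in increasing order of $p$, to the seed with index $j$. With exact matrix functions, it would therefore compute $M_j$ times this seed.

\emph{Accuracy.}
Each $M_j$ has at most $J=2+\log_2T$ factors. We have $\norm{K_p}\le2$, and $\norm{M_0}\le e^{\Lambda/2}$ if $Y\preceq\Lambda I$. Suppose each factor is replaced by a matrix within spectral distance $\xi\le1$. Changing one factor at a time shows that the product moves by at most $2\sqrt n\,J3^Je^{\Lambda/2}\xi$ in Frobenius norm. This is at most $1/T$ for some $\xi$ with $\log(1/\xi)=O(\log(12nT/\delta))$.

The matrix inverted in $K_p$ has spectrum in $[1/2,1+\eta b(p)]$. Chebyshev iteration approximates $K_p$ within $\xi$ by a polynomial of degree $\tO(\sqrt{1+\eta b(p)})$ in this matrix. For the exponential, we use the following fact~\cite[Theorem~4.1]{sv}: on $[0,a]$, the function $e^{-x}$ is within $\xi'$ of a polynomial of degree $O(\sqrt{(a+\log(1/\xi'))\log(1/\xi')})$. We apply it to
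\[
 e^{Y/2}=e^{\Lambda/2}\exp\bigl(-(\Lambda I-Y)/2\bigr),\qquad -\eta TI\preceq Y\preceq\Lambda I,
\]
and obtain degree $D_0=\tO(\sqrt{1+\eta T})$. We may use the Chebyshev interpolant, which loses a factor $O(\log D_0)$ in accuracy and is computed once in $O(D_0^2)=\tO(T)$ operations. None of these polynomials depends on the seeds being multiplied.

\emph{Queries.}
A window of $\tau$ rounds draws at most $2\tau$ seeds, each with $m+m^2=\tO(1)$ columns. Each column passes through at most $J$ polynomials of degree $\tO(\sqrt{1+\eta T})$, at one query per degree. Computing $\ell_t$ takes one more query per round.

\emph{Operations.}
Consider a factor of degree $D$ and a batch of $q$ columns. If $q\le n$, one matrix product splits into $\lceil n/q\rceil^2$ products of $q\times q$ matrices. Each costs $O(q^{5/2})$~\cite{cw}, so the batch costs $O(Dn^2\sqrt q)$. If $q>n$, we instead form the factor within error $\xi$ in $\tO(n^3)$ operations, by Gaussian elimination or by scaling and squaring, and multiply directly. In both cases, the cost is $\tO(n^2(q+D\sqrt q))$.

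For $K_p$, we have $q=\tO(b(p))$ and $D=\tO(\sqrt{b(p)})$. Including the summation of its loss matrices, it costs $\tO(n^2b(p))$. Since $\sum_{p\le\tau}b(p)\le\tau(1+\log_2\tau)$, all resolvents cost $\tO(n^2\tau)$. The exponential is applied to $\tO(1)$ batches of $\tO(\tau)$ columns, at total cost $\tO(n^2\tau+n^2D_0\sqrt\tau)$. All remaining steps cost $\tO(n^2)$ per round.
\end{proof}

\subsubsection{Proof of Lemma~\ref{lem:potential}}
\begin{proof}
Fix a window that starts after round $s$, and write $G_{(q,p]}=\sum_{j=q+1}^pG_{s+j}$. Then
\[
 G_{(q,p]}=(c_q-c_p)I-\eta\sum_{j=q+1}^pL_{s+j}\preceq(c_q-c_p)I,
 \qquad
 K_p=c_{p^-}\bigl(c_{p^-}I-G_{(p^-,p]}\bigr)^{-1}.
\]
For all indices of the window, including the closing index, define
\[
 \Phi_0=\tr e^Y=\fro{M_0}^2,\qquad
 \Phi_p=\Phi_{p^-}+\Gamma\bigl(G_{(p^-,p]},c_{p^-},M_{p^-}\bigr).
\]
If the window is still open after round $t=s+p$, set $\Psi_t=\Phi_p$. If it closes in round $t$, let $\Psi_t$ be the value $\Phi_0$ of the next window. In particular, $\Psi_0=n$.

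Call $p,p^-,(p^-)^-,\ldots,0$ the \emph{chain} of $p$. We claim that, for every $q$ in this chain and every symmetric $S'\prec c_pI$,
\begin{equation}\label{eq:chain}
 \Phi_q+\Gamma\bigl(G_{(q,p]}+S',c_q,M_q\bigr)\le\Phi_p+\Gamma(S',c_p,M_p).
\end{equation}
Equality holds for $q=p$. For $q\ge1$, we have $G_{(q,p]}+S'\prec c_qI$. Lemma~\ref{lem:merge} with $S=G_{(q^-,q]}$, $c=c_{q^-}$, $c'=c_q$, and $M=M_{q^-}$ then shows that the left side does not increase when $q$ is replaced by $q^-$. This proves \eqref{eq:chain}.

For (a), take $q=0$ and $S'=0$, and put $S=G_{(0,p]}\prec I$. By \eqref{eq:gamma},
\begin{equation}\label{eq:refresh}
 \Phi_p\ge\Phi_0+\Gamma(S,1,M_0)=\tr\bigl(e^Y(I-S)^{-1}\bigr)\ge\tr(e^Ye^S)\ge\tr e^{Y+S}.
\end{equation}
We used $(1-x)^{-1}\ge e^x$ for $x<1$, and then the Golden--Thompson inequality~\cite[Section~IX.3]{bhatia}. This proves (a). It also shows that a refresh cannot increase the potential.

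For (b), we prove $\Phi_p\ge c_p\fro{M_p}^2$ by induction. Equality holds for $p=0$. For $p\ge1$, put $D=c_{p^-}I-G_{(p^-,p]}\succeq c_pI$. The induction hypothesis and \eqref{eq:gamma} give
\[
 \Phi_p\ge c_{p^-}^2\tr\bigl(M_{p^-}^\top D^{-1}M_{p^-}\bigr)=\tr\bigl(M_p^\top DM_p\bigr)\ge c_p\fro{M_p}^2 .
\]
Since $c_p\ge1/2$, part (b) follows.

For (c), let $t=s+p+1$. The index $(p+1)^-$ lies in the chain of $p$, because it arises from $p$ by deleting its trailing binary ones. Apply \eqref{eq:chain} with this index and $S'=G_t$, and use \eqref{eq:refresh} if the window closes:
\[
 \Psi_t\le\Phi_{p+1}\le\Phi_p+\Gamma(G_t,c_p,M_p).
\]
Since $c_pI-G_t\succeq c_{p+1}I\succeq I/2$, equation \eqref{eq:gamma} bounds the last term by $\tr(M_p^\top(G_t+2G_t^2)M_p)$. Finally, $G_t^2\preceq\beta^2\ell_t^2I+\eta^2L_t^2\preceq\eta^2(\ell_tI+L_t)$, so
\[
 G_t+2G_t^2\preceq(\beta+2\eta^2)\ell_tI-(\eta-2\eta^2)L_t=\eta(1-2\eta)(\ell_tI-L_t).\qedhere
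\]
\end{proof}

\subsubsection{Proof of Theorem~\ref{thm:window}}
\begin{proof}
The condition on $R$ gives $\eta\le1/8$ and $\eta^2B\le\Lambda/4$.

\emph{Reduction to exact sampling.}
The seed of round $t$ may be processed early, but it affects no earlier play. Conditional on $x_1,\ldots,x_{t-1}$, it is therefore standard Gaussian, while $L_t$ and $\widetilde M^{(t)}$ are fixed. Consider the ideal learner that draws $x_t$ from $\mu_{\widetilde M^{(t)}}$, or plays $e_1$ if $\widetilde M^{(t)}=0$. By Lemma~\ref{lem:select}, the laws of $(x_1,\ldots,x_T)$ under the two learners differ by at most $9Te^{-m/24}\le\delta/2$ in total variation. The regret and the window lengths are functions of the plays. It thus suffices to analyze the ideal learner with failure probability $\delta/2$.

\emph{Regret.}
Let $t_\star$ be the first $t$ with $1+\Psi_t>e^\Lambda$, or $\infty$ if there is none. In a round $t\le t_\star$, Lemma~\ref{lem:potential}(a) gives $Y\preceq\Lambda I$. Write $M=M^{(t)}$, which is invertible, and $\widetilde M=\widetilde M^{(t)}$. By Lemma~\ref{lem:implement}, $\fro{\widetilde M-M}\le1/T$. If $\widetilde M\ne0$, the normalizations of $M$ and $\widetilde M$ to unit Frobenius norm differ by at most $2/(T\fro M)$. Since $\norm{L_t}\le1$,
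\[
 \E[\ell_t\mid x_1,\ldots,x_{t-1}]-\frac{\tr(M^\top L_tM)}{\fro M^2}\le\frac4{T\fro M}.
\]
This also holds if $\widetilde M=0$, because then $\fro M\le1/T$. Parts (b) and (c) of Lemma~\ref{lem:potential} now give
\[
 \E[\Psi_t\mid x_1,\ldots,x_{t-1}]-\Psi_{t-1}\le\frac{4\eta\fro M}T\le\frac{\sqrt{2\Psi_{t-1}}}{2T}\le\frac{1+\Psi_{t-1}}T .
\]
Hence $\E[1+\Psi_{\min\{T,t_\star\}}]\le e(n+1)$, and Markov's inequality yields $\Prob(t_\star\le T)\le e(n+1)e^{-\Lambda}\le\delta/2$. On the event $t_\star>T$, Lemma~\ref{lem:potential}(a) implies
\begin{equation}\label{eq:lossbound}
 \beta\sum_{t=1}^T\ell_t-\eta L_\star=\lambda_{\max}\Bigl(\sum_{t=1}^TG_t\Bigr)\le\Lambda .
\end{equation}
Since $(1-4\eta)^{-1}\le1+8\eta\le2$,
\[
 \Reg\le8\eta B+\frac{2\Lambda}\eta=\frac{32B\Lambda}R+\frac R2\le R .
\]

\emph{Cost.}
Summing the query bound of Lemma~\ref{lem:implement} over the windows gives $\tO(T\sqrt{1+\eta T})=\tO(T+T^{3/2}R^{-1/2})$ on every run. Next, let $\nu\le T$ be the number of nonempty windows, and let $\tau_1,\ldots,\tau_\nu$ be their lengths. In each closed window, $\beta$ times the learner's loss exceeds $1/4$. On the event \eqref{eq:lossbound}, we therefore have $\nu\le1+4(\eta B+\Lambda)$, and
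\[
 (1+\eta T)\nu\le T+T(\eta+4\eta^2B+4\eta\Lambda)=O(T\Lambda).
\]
By Cauchy--Schwarz,
\[
 \sum_{i=1}^\nu\sqrt{(1+\eta T)\tau_i}\le\sqrt{(1+\eta T)\nu T}=O(T\sqrt\Lambda).
\]
Lemma~\ref{lem:implement} thus bounds the number of operations by $\tO(n^2T)$ on this event. If this count is ever exceeded, the learner plays $e_1$ in all remaining rounds. The bound then holds on every run, and the success event is unchanged.
\end{proof}

\section{Proofs for Section~\ref{sec:lower}}\label{app:lower}
We use three standard Gaussian estimates~\cite{ds,vershynin}, valid for $u\ge0$.
\begin{enumerate}
\item[(G1)] A standard Gaussian $a\times b$ matrix has norm at most $\sqrt a+\sqrt b+u$ with probability at least $1-e^{-u^2/2}$.
\item[(G2)] A standard Gaussian vector in $\R^a$ has norm at least $\sqrt a-1-u$ with probability at least $1-e^{-u^2/2}$.
\item[(G3)] An $N\times N$ matrix with independent centered Gaussian entries of variance at most one has norm at most $C_2\sqrt N$ with probability at least $0.99$, where $C_2$ is universal.
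\end{enumerate}

\subsection{Proof of Lemma~\ref{lem:triangular}}
The first step is the Wishart conditioning argument of \citet{bhsw}. The second completes each innovation to a full Gaussian vector, a device also used by \citet{zhou}.
\begin{proof}
Let $P_j$ project onto the orthogonal complement of $v_1,\ldots,v_j$, with $P_0=I$, and put $d_j=n-T-j+1\ge1$. Starting from $A_1=ZZ^\top$, define
\[
 \alpha_j=(v_j^\top A_jv_j)^{1/2},\qquad
 z_j=A_jv_j/\alpha_j,\qquad
 A_{j+1}=A_j-z_jz_j^\top .
\]
Let $\mathcal F_j$ be generated by $z_1,\ldots,z_j$.

\emph{Conditional law.}
We show by induction that $v_1,\ldots,v_j$ are $\mathcal F_{j-1}$-measurable and that, conditional on $\mathcal F_{j-1}$, the matrix $A_j$ has the law of $EE^\top$, where $E$ has $d_j$ independent $\mathcal N(0,P_{j-1})$ columns. This holds for $j=1$.

Assume the claim for $j$ and condition on $\mathcal F_{j-1}$. The vector $y=E^\top v_j$ is standard Gaussian in $\R^{d_j}$ and is independent of $P_jE$. With $\hat y=y/\norm y$, the decomposition $E=v_jy^\top+P_jE$ gives
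\[
 \alpha_j=\norm y,\qquad
 z_j=\alpha_jv_j+g_j,\qquad g_j:=P_jE\hat y,\qquad
 A_{j+1}=P_jE(I-\hat y\hat y^\top)E^\top P_j .
\]
Given $y$, the vector $g_j$ has law $\mathcal N(0,P_j)$ and is independent of $P_jE(I-\hat y\hat y^\top)$. Hence $A_{j+1}$ has the claimed law conditional on $\mathcal F_j$. Since $A_{j+1}v_j=0$, the reply $9nWv_j=\sum_{i\le j}z_iz_i^\top v_j$ is $\mathcal F_j$-measurable, and so is $v_{j+1}$. This completes the induction.

Set $F=n^{-1/2}V^\top[z_1,\ldots,z_N]$. Since $A_{N+1}V=0$, we have $FF^\top=9V^\top WV$. Each $z_j$ is orthogonal to $v_1,\ldots,v_{j-1}$, so $F$ is lower triangular, with $F_{jj}=\alpha_j/\sqrt n$.

\emph{Gaussian completion.}
Let $\Xi\in\R^{N\times N}$ be independent of $Z$, with independent standard Gaussian entries on and above the diagonal and zeros below it. Put $\tilde g_j=g_j+\sum_{i\le j}\Xi_{ij}v_i$. Conditional on $\mathcal F_{j-1}$ and the first $j-1$ columns of $\Xi$, this vector is standard Gaussian in $\R^n$. Therefore $\widetilde G=[\tilde g_1,\ldots,\tilde g_N]$ is a standard Gaussian $n\times N$ matrix, and
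\[
 \sqrt n\,F=\diag(\alpha_1,\ldots,\alpha_N)+V^\top\widetilde G-\Xi .
\]
We have $\sqrt{d_j}\ge\sqrt{n-2N}\ge\sqrt n-\sqrt{2N}$. Apply (G2) with $u=4\sqrt N$ to every $\alpha_j$, (G1) with $u=4$ to $\widetilde G$, and (G3) to $\Xi$. Except with probability $Ne^{-8N}+e^{-8}+0.01<1/10$,
\[
 \min_j\alpha_j\ge\sqrt n-7\sqrt N,\qquad
 \norm{\widetilde G}\le\sqrt n+5\sqrt N,\qquad
 \norm\Xi\le C_2\sqrt N .
\]
On this event, $\sqrt n\sym F\succeq(\min_j\alpha_j-\norm{\widetilde G}-\norm\Xi)I\succeq-(12+C_2)\sqrt N\,I$. Both claims follow with $C_1=12+C_2$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:count}}
\begin{proof}
The matrix $D=F^\top+2\gamma I$ is triangular with diagonal entries at least $1/2$. Its inverse $E$ therefore satisfies $\tr E\le2N$. Since $\sym D\succeq\gamma I$,
\[
 \sym E=E^\top(\sym D)E\succeq\gamma E^\top E .
\]
Taking traces gives $\fro E^2\le2N/\gamma$. The claim follows from
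\[
 \norm X_*=\norm{EDX}_*\le\fro E\fro{DX}\le\fro E\bigl(\fro{F^\top X}+2\gamma\fro X\bigr).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}}
\begin{proof}
Take $c=1/1500$ and $C=C_1^2$, and put $\gamma=\sqrt{R/T}\le c$. Suppose a learner makes at most $Q<cT/\gamma$ queries and has expected regret at most $R$ on $\Aad(n,T,B)$. With $N=Q+T$,
\begin{equation}\label{eq:Nsmall}
 N<\frac T{750\gamma},\qquad n\ge\frac{CT}{\gamma^3}\ge\frac{C_1^2N}{\gamma^2}\ge2N .
\end{equation}
Run the learner against \eqref{eq:instance}. On transcripts that no valid adversary produces, extend its behavior measurably within the same budget.

By (G1), $\norm W\le1$ with probability at least $1-e^{-n/2}\ge1/2$. For each such $W$, the adversary is valid and the regret is nonnegative. Markov's inequality then gives $\Reg\le3R$ with conditional probability at least $2/3$. Overall, $\Prob(\Reg\le3R)\ge1/3$.

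\emph{Reduction to products with $W$.}
Fix the learner's private randomness. The projectors $\Pi_s$ are determined by its own plays, so the single product $Wv$ determines $L_sv$ for all $s<t$. At the end of the game, append the products $Wx_1,\ldots,Wx_T$. Replace each queried vector by its normalized component orthogonal to the earlier ones, omit it if this component vanishes, and pad the sequence to length $N$. This gives a matrix $V$ as in Lemma~\ref{lem:triangular} whose range contains all plays.

By that lemma and \eqref{eq:Nsmall}, the factor $F$ satisfies the hypotheses of Lemma~\ref{lem:count} with probability at least $9/10$. This remains true after averaging over the private randomness. Since $9/10+1/3>1$, there is an outcome on which these hypotheses hold and $\Reg\le3R$. Fix one.

\emph{The matrix of plays.}
Let $X=V^\top[x_1,\ldots,x_T]$. It has the same nonzero singular values as $[x_1,\ldots,x_T]$, so $\fro X^2=T$. By \eqref{eq:regsplit},
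\[
 \fro{F^\top X}^2=9\sum_tx_t^\top Wx_t\le54R,\qquad
 \sum_t\norm{\Pi_tx_t}^2\le6R\le\frac T2 .
\]
Let $q_t$ be the normalization of $(I-\Pi_t)x_t$, or zero if this vector vanishes. The nonzero $q_t$ are orthonormal, so $\norm{[q_1,\ldots,q_T]}\le1$. By duality of the spectral and nuclear norms,
\[
 \norm X_*\ge\sum_tq_t^\top x_t=\sum_t\norm{(I-\Pi_t)x_t}\ge\sum_t\bigl(1-\norm{\Pi_tx_t}^2\bigr)\ge\frac T2 .
\]
Lemma~\ref{lem:count} now yields
\[
 \frac{T^2}4\le\frac{2N}\gamma\bigl(\sqrt{54R}+2\sqrt R\bigr)^2\le\frac{176NR}\gamma=176\,\gamma NT .
\]
Thus $N\ge T/(704\gamma)$, which contradicts \eqref{eq:Nsmall}. We conclude that $Q\ge cT/\gamma=cT^{3/2}R^{-1/2}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:matching}}\label{app:results}
\begin{proof}
Take $c$ from Theorem~\ref{thm:lower} and let $C$ be sufficiently large. That theorem gives the adaptive lower bound. The hypotheses imply $n\ge CT$, so $\delta=1/(2T)$ gives $\Lambda=\log(24nT)=O(\log n)$. Hence Theorem~\ref{thm:window} applies with target $R/2$. Since the regret never exceeds $T$, its expectation is at most $R/2+\delta T\le R$. Since $R\le T$, the number of queries is $\tO(T^{3/2}R^{-1/2})$. For oblivious adversaries, Theorem~\ref{thm:oja} with $k=\sigma=1$ uses at most $2T$ queries and has expected regret at most $1.6\sqrt{B\log(en)}+2\log(en)\le R$.
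\end{proof}

\end{document}
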